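\documentclass[reqno,12pt]{amsart}
\usepackage{amsmath,amssymb}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{coro}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defin}[thm]{Definition}
\numberwithin{equation}{section}
\newcommand{\ep}{\varepsilon}
\newcommand{\de}{\delta}
\newcommand{\la}{\lambda}
\newcommand{\ga}{\gamma}
\newcommand{\al}{\alpha}
\newcommand{\om}{\omega}
\newcommand{\g}{\mathbf g}
\newcommand{\bC}{\mathbf C}
\newcommand{\bG}{\mathbf G}
\newcommand{\bS}{\mathbf S}

\begin{document}

\title[The critical density of bad lines]{Oriented percolation in a random environment: the critical density of bad lines and percolation at criticality}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Consider planar oriented site percolation in which each horizontal line is independently bad with probability $\de$ and good otherwise. Sites are open with probability $p_B$ on bad lines and $p_G>p_c$ on good ones. Kesten, Sidoravicius and Vares proved that the critical density $\de_c$ of bad lines is positive. We prove that $\de_c\sim\kappa\,p_B/\log(1/p_B)$ as $p_B\to0$, and we identify $\kappa$. We also prove that for small $p_B$ the model percolates at $\de=\de_c$, so that its phase transition is discontinuous. If the parameter of a bad line is random with law $Q$, then percolation occurs for some $\de>0$ if and only if $\int p^{-1}\log(1/p)\,Q(dp)<\infty$.
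\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Let $\widetilde{\mathbb Z}^2_+$ be the set of $(x,y)\in\mathbb Z\times\mathbb Z_+$ with $x+y$ even, with oriented edges from $(x,y)$ to $(x\pm1,y+1)$, and let $H_i$ be its line at height $i$. An \emph{environment} is an i.i.d.\ sequence $\xi=(p_i)_{i\ge0}$ with values in $(0,1]$. Given $\xi$, the sites are open independently, those of $H_i$ with probability $p_i$. Let $\Theta$ be the probability, averaged over $\xi$, that an infinite oriented path of open sites starts at the origin. If $\Theta>0$, the zero--one law shows that the conditional probability of this event is positive for almost every $\xi$. We speak of \emph{exponential decay} if the averaged probability of an open path from the origin to $H_n$ is exponentially small in $n$.

Let $p_c$ be the critical value of the homogeneous model and fix $p_G\in(p_c,1]$. In the model of Kesten, Sidoravicius and Vares \cite{KSV}, $p_i=p_B$ with probability $\de$ (a \emph{bad} line) and $p_i=p_G$ otherwise (a \emph{good} line). Their theorem says that
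\[
\de_c(p_G,p_B):=\sup\{\de:\Theta(p_G,p_B,\de)>0\}
\]
is positive for every $p_B>0$. We find the asymptotics of $\de_c$ for small $p_B$, and we determine what happens at $\de_c$. Write $\theta$ and $s$ for the percolation probability and the right edge speed of the homogeneous model with parameter $p_G$, and set
\[
\kappa=\frac{s\,\theta^2}{2p_G^2}.
\]

\begin{thm}\label{main}
Let $p_G\in(p_c,1]$.

\noindent{\rm(a)} As $p_B\to0$,
\[
\de_c(p_G,p_B)=(\kappa+o(1))\,\frac{p_B}{\log(1/p_B)}.
\]
{\rm(b)} For every $\ep>0$ there is $p^*>0$ such that, for $0<p_B\le p^*$,
\[
\Theta\big(p_G,p_B,\de_c(p_G,p_B)\big)\ge\theta-\ep,
\]
while there is exponential decay for every $\de>\de_c(p_G,p_B)$.
\end{thm}

Thus $\Theta$ stays close to its value at $\de=0$ up to and including $\de_c$, and then jumps to zero. Both parts follow from a statement which is uniform in the law of the bad lines. For an environment with values in $(0,p_G]$ put
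\[
M_0=E\big[p_1^{-1};\,p_1<p_G\big],\qquad M_1=E\big[p_1^{-1}\log(1/p_1);\,p_1<p_G\big].
\]

\begin{thm}\label{general}
Let $p_G\in(p_c,1]$ and $\ep>0$. There is $\eta>0$ such that for every environment with values in $(0,p_G]$ and $M_0\le\eta$, either $\Theta\ge\theta-\ep$ or there is exponential decay. The first alternative holds if $M_1\le\kappa-\ep$, and the second holds if $M_1\ge\kappa+\ep$.
\end{thm}

\begin{coro}\label{llogl}
Let $p_G\in(p_c,1]$ and let $Q$ be a probability measure on $(0,p_G)$. Let $p_i$ be sampled from $Q$ with probability $\de$ and equal $p_G$ otherwise. Then $\Theta>0$ for some $\de>0$ if and only if $\int p^{-1}\log(1/p)\,Q(dp)<\infty$.
\end{coro}

Our proof of percolation at $\de_c$ needs $p_B$ to be small. We do not know whether the conclusion holds for every $p_B<p_c$.

\medskip
The results are connected with three lines of earlier work.

\noindent$\bullet$ Hil\'ario, S\'a, Sanchis and Teixeira \cite{HSST2} gave a shorter proof that $\de_c>0$, and extended it to defects of geometrically distributed intensity. Neither \cite{KSV} nor \cite{HSST2} determines the order of $\de_c$. At the other end of the range of $p_B$, Leproult and Vares \cite{LV} recently proved that $\de_c(p_G,p_c)=1$. For defects parallel to the direction of growth see \cite{BDS}, and for moment conditions in a non-oriented model see \cite{HSST1}. We take from \cite{KSV} the idea of grouping bad lines into a hierarchy of clusters separated by porous media.

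\noindent$\bullet$ The homogeneous model does not percolate at its critical point \cite{BG}. The jump in Theorem \ref{main} is reminiscent of the one in $1/|x-y|^2$ percolation \cite{AN}. For the contact process with temporal disorder, a non-rigorous renormalization and simulations \cite{VH,BVH} predict that the critical survival probability decays like $1/\log n$. By Theorem \ref{main}(b), the corresponding statement is false in the present model for small $p_B$. The two operations of Section \ref{sec:constr} are nevertheless versions of the decimation rules of \cite{VH,BVH}; see also \cite{AKPR}.

\noindent$\bullet$ The renormalization leads to the coalescence equation of Derrida and Retaux \cite{DR,CDDS}. The critical manifold of its discrete version was found by Collet, Eckmann, Glaser and Martin \cite{CEGM}, and Proposition \ref{ext}(b) adapts their argument as presented in \cite{CDHLS}. Lemma \ref{window} is a variant of \cite[Proposition 1]{CDHLS} which tolerates errors in the recursion.

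\medskip
Here is the picture behind the proof. A bad line is crossed about once in every $p_G^2/(\theta^2p_B)$ sites, and we call this number its resistance. Two obstacles of large resistances $a$ and $a'$ at distance $\ell$ act as one obstacle of resistance $aa'/(s\ell)$. An obstacle becomes harmless at scales larger than its resistance. At scale $\ell=e^t$, weight each obstacle by $2a/s$ and let $\nu$ be the resulting intensity of $x=\log(a/\ell)$. Then, approximately,
\[
\partial_t\nu=\partial_x\nu+\tfrac12\,\nu*\nu\qquad(x>0).
\]
The total mass $u$ and first moment $v$ of a solution satisfy $v'=u(v-1)$, so the threshold is $v=1$, that is, $M_1=\kappa$. At the threshold $u$ still decays like $1/t$, and this is enough for percolation.

Section \ref{sec:layers} defines the resistance and proves a criterion for extinction. Section \ref{sec:constr} constructs the clusters, and Sections \ref{sec:pass} and \ref{sec:drill} prove the merging rule. Section \ref{sec:flow} derives an inequality corresponding to the equation above, and Section \ref{sec:concl} concludes.

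\section{Layers and their resistance}\label{sec:layers}

From now on all $p_i$ lie in $(0,p_G]$. We halve the horizontal coordinate, so that line $i$ is $\mathbb Z+i/2$ and paths make steps $\pm1/2$. A \emph{window} is a finite set of consecutive sites of one line.

A \emph{layer} is a finite word $W$ with letters in $(0,p_G]$, and $|W|$ is its length. The letter $p_G$ is good and the others are bad. We write $\g^n$ for the layer of $n$ good letters, and $W_n=(p_1,\dots,p_n)$ for the random layer. A layer of length $n$ defines site percolation on the lines $1,\dots,n$. A \emph{crossing} is an oriented path from line $0$ (the bottom) to line $n$ (the top) whose sites on lines $1,\dots,n$ are open. We write $A\to B$ if some crossing starts in $A$ and ends in $B$. In a concatenation $UV$, the top of $U$ is the bottom of $V$. Two crossings which change their order share a site, and the pointwise maximum and minimum of two crossings are crossings.

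Let $r(W)$ be the rightmost top site reached from $(-\infty,0]$, and put
\[
Y(W)=|W|/2-r(W)\in\mathbb Z_+.
\]
For a bottom site $x$ and a top site $y$, the event $(-\infty,x]\to[y,\infty)$ has probability $P(r(W)\ge y-x)$. Hence, if $X$ is the leftmost bottom site from which $[y,\infty)$ is reached, the \emph{backward edge} $y-X$ has the law of $r(W)$.

We use two standard facts on the supercritical homogeneous model; see \cite{D} and, for the site version, \cite{DS}.
\begin{itemize}
\item[(H1)] $0<s\le1$, $E\,r(\g^n)\ge sn/2$, and $r(\g^n)/n\to s/2$ in $L^1$.
\item[(H2)] For each parameter $p>p_c$ there are $C,c>0$ such that, for every finite subset $A$ of a line, the probability that no infinite open path starts in $A$ is at most $Ce^{-c|A|}$.
\end{itemize}

\begin{lemma}\label{res}
For each layer $W$ there is a number $a(W)\in[0,\infty)$, its \emph{resistance}, with the following property. If $f(z)$ is the probability that no crossing visits a given window of $z$ sites, on any of the lines $0,\dots,|W|$, then
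\begin{equation}\label{f}
e^{-(z+|W|)/a(W)}\le f(z)\le e^{-z/a(W)}.
\end{equation}
In particular,
\begin{equation}\label{f2}
1-f(z)\le (z+|W|)/a(W).
\end{equation}
The resistance of a sublayer of $W$ is at most $a(W)$.
\end{lemma}

\begin{proof}
Let $n=|W|$ and write $f_i$ for the function attached to line $i$. By Harris' inequality $-\log f_i$ is subadditive, so $-z^{-1}\log f_i(z)$ converges to its infimum. Since $f_i(z+n)\le f_j(z)$ for all $i,j$, the limit does not depend on $i$. Call it $1/a(W)$; this gives the upper bound. The events attached to windows with $n$ sites between them are independent, so $f_i(k(z+n))\le f_i(z)^k$. Letting $k\to\infty$ gives the lower bound. Finally, a crossing of $W$ contains a crossing of each sublayer.
\end{proof}

\begin{lemma}\label{planar}
Let $x$ be a bottom site and $y$ a top site of $W$.

\noindent{\rm(a)} Suppose that a crossing starts at $x$, a crossing ends at $y$, $(-\infty,x]\to[y,\infty)$ and $[x,\infty)\to(-\infty,y]$. Then $x\to y$.

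\noindent{\rm(b)} If $x$ starts a crossing of the first $|W|-1$ letters but no crossing of $W$, then one of the events $(-\infty,x]\to[x,\infty)$ and $[x,\infty)\to(-\infty,x]$ fails. The same holds for $y$ and crossings of the last $|W|-1$ letters which end at $y$.
\end{lemma}

\begin{proof}
(a) If the first two crossings meet we are done. Otherwise, say the one from $x$ lies to the left of the one to $y$. A crossing from $(-\infty,x]$ to $[y,\infty)$ meets the former and later the latter.

(b) Crossings which realize the two events cannot meet the path from $x$. On line $|W|-1$ they are therefore on opposite sides of it, at distance at least $2$. They end in the same strict order in which they started, a contradiction. The argument for $y$ is the same.
\end{proof}

Below, $\preceq$ is stochastic domination, the summands are independent, and $\mathcal E$ is exponential with mean one.

\begin{lemma}\label{edge}
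For any layers $U,J,V$, possibly empty,
\[
r(UV)\preceq r(U)+r(V),\qquad
Y(UJV)\preceq Y(U)+Y(V)+|J|+a(UJV)\,\mathcal E.
\]
\end{lemma}

\begin{proof}
For the first relation, restart from all top sites of $U$ in $(-\infty,r(U)]$.

For the second, let $W=UJV$, $k\in\mathbb Z_+$ and $y=|W|/2-k$. Let $\Gamma$ be the rightmost crossing of $U$ which starts in $(-\infty,0]$, and let $\Gamma'$ be the leftmost crossing of $V$ which ends in $[y,\infty)$. Then $\Gamma$ ends at $X=|U|/2-Y_U$ and $\Gamma'$ starts at $X'=y-|V|/2+Y_V$, where $Y_U,Y_V$ are independent copies of $Y(U),Y(V)$.

The value of $\Gamma$ gives no information on the sites strictly to its left. Likewise, $\Gamma'$ gives none on the sites strictly to its right. Resample all other sites of $U$ and $V$. The new configuration of $W$ has the original law and is independent of $(\Gamma,\Gamma')$.

Suppose it has a crossing which visits $[X'+|J|/2,X]$ on the bottom of $J$. This crossing reaches the top of $J$ in $[X',\infty)$. Replace it in $U$ by its minimum with $\Gamma$, and in $V$ by its maximum with $\Gamma'$. The result is a crossing from $(-\infty,0]$ to $[y,\infty)$ in the original configuration. The window in question has $(k+1-Y_U-Y_V-|J|)^+$ sites, so \eqref{f} gives
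\[
P(Y(W)\le k)\ge P\big(Y_U+Y_V+|J|+\lfloor a(W)\mathcal E\rfloor\le k\big).\qedhere
\]
\end{proof}

The dichotomy in Theorem \ref{general} will be decided by the condition
\begin{equation}\label{R}
E\,a(W_n)\le3n\quad\text{for all }n\ge1.\tag{R}
\end{equation}

\begin{prop}\label{ext}
{\rm(a)} If \eqref{R} fails, there is exponential decay.

\noindent{\rm(b)} For each $\ep>0$ there is $C_*=C_*(p_G,\ep)\ge1$ such that \eqref{R} implies
\[
E\Big[a(W_n)\log^+\frac{a(W_n)}{C_*n}\Big]\le(1+\ep)\frac{sn}2\quad\text{for all }n\ge1.
\]
\end{prop}

\begin{proof}
(a) Let $|W|=n$ and $a=a(W)$. If no crossing starts in $(-z,0]$, then $Y(W)\ge z$. Hence
\[
E\,Y(W)\ge\sum_{z\ge1}e^{-(z+n)/a}\ge ae^{-(n+1)/a}\ge a-n-1.
\]
If $E\,a(W_n)>3n$, the averaged mean of $r(W_n)$ is therefore negative. As $r(W_n)\le n/2$, there is $\la>0$ with $Ee^{\la r(W_n)}<1$. By Lemma \ref{edge}, $P(r(W_{kn})\ge0)$ is exponentially small in $k$. By symmetry, twice this probability bounds the probability that the origin is joined to $H_{kn}$.

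(b) Let $\eta$ be small, with $1/\eta$ an integer, and put $s'=s(1+\eta)^2/(1-\eta)$. We choose integers $k_0$, then $R$, then $C_*$, each large in terms of the earlier constants. Call a layer $U$ \emph{strong} if $a(U)>C_*|U|$.

We first claim that if $U,U'$ are strong and of length $n$, and $|V|=(k-1)n$ with $k_0\le k\le R$, then
\begin{equation}\label{pair}
a(UVU')\ge\frac{a(U)a(U')}{s'kn}.
\end{equation}
Fix a window of $z=n/\eta$ sites on the top of $U$. The top sites of $V$ reached from it lie in a window of mean size at most $z+2E\,r(\g^{|V|})^+$. By \eqref{f2} and (H1), the probability $q$ that a crossing of $UVU'$ visits the fixed window satisfies
\[
q\le\frac{z+n}{a(U)}\cdot\frac{z+n+2E\,r(\g^{|V|})^+}{a(U')}\le\frac{(1+\eta)^2zskn}{a(U)a(U')}\le\eta.
\]
By \eqref{f}, $z/a(UVU')\le-\log(1-q)\le q/(1-\eta)$. This proves \eqref{pair}.

Now fix $n$, and let $\la\in(0,1)$ satisfy $(RC_*)^{-\la}\ge1-\eta$. Put $B_j=a(W_{R^jn})/(C_*R^jn)$ and
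\[
\Phi_j=C_*E\big[B_j^{1-\la}\log^+B_j\big],\qquad L_j=C_*E\big[B_j^{1-\la};\,B_j>1\big].
\]
By \eqref{R}, $L_j\le3$ and $\Phi_j\le3/\la$. Cut $W_{R^{j+1}n}$ into $R$ equal blocks. Each is strong with probability at most $L_j/C_*$. If a block has value $B$, then $B_{j+1}\ge B/R$. If two strong blocks have values $B,B'$ and their indices differ by $k\ge k_0$, then \eqref{pair} gives $B_{j+1}\ge C_*BB'/(s'kR)\ge BB'$. Keeping only the events that exactly one or exactly two blocks are strong, we get
\[
\Phi_{j+1}\ge\Big(1-\frac{RL_j}{C_*}\Big)\Big[R^\la(\Phi_j-L_j\log R)+\frac{2\Phi_jL_j}{C_*^\la s'}\sum_{k=k_0}^{R-1}\frac{R-k}{kR}\Big].
\]
The sum is at least $(1-\eta)\log R$. So if $\Phi_j\ge\Phi_*:=(2(1-\eta)^2/s'-\eta)^{-1}$, then
\[
\Phi_{j+1}\ge(1-RL_j/C_*)(1+\eta L_j)R^\la\Phi_j\ge R^\la\Phi_j.
\]
Since $(\Phi_j)$ is bounded, $\Phi_0<\Phi_*$. Let $\la\downarrow0$, and note that $\Phi_*\le(1+\ep)s/2$ for small $\eta$.
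\end{proof}

\section{Construction of clusters and gaps}\label{sec:constr}

\noindent{\bf Constants.} We choose a small $\ep\in(0,s/40)$, then a large integer $m$, and then a large $T$. Constants $C,c>0$ may depend on $p_G,\ep,m$, and those in $O(\ep)$ on $p_G$ only. The symbol $o(1)$ refers to $T\to\infty$, uniformly in the law of the environment and in all layers and indices. All statements are made for $T$ large enough. For real $\ell\ge1$ put
\[
t_\ell=T+\log\ell,\qquad K_\ell=t_\ell^{1/10},\qquad d_\ell=\ell/K_\ell,\qquad h_\ell=\ell/K_\ell^2.
\]
These increase with $\ell$. Put also $t_0=T$ and $h_0=h_1/e$, so that $h_\ell\le eh_{\ell-1}$ for all integers $\ell\ge1$. For a nonempty layer $J$ define
\[
J^+=\g^mJ\g^m,\qquad b(J)=\max\{a(J^+),|J|\}\ge1.
\]

\begin{defin}\label{porous}
A \emph{porous} layer comes with a family of disjoint sublayers, its \emph{grains}, each of which has a \emph{rank}. A grain of rank $j$ has \emph{size} $d_j$. A porous layer $G$ is \emph{crowded} if the total size of its grains exceeds $\ep|G|$. The porous layers of rank $0$ are the $\g^n$, $n\ge0$, and have no grains. Those of rank $j\ge1$ are the layers
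\begin{equation}\label{chain}
G_0J_1G_1\cdots J_kG_k,\qquad k\ge1,
\end{equation}
where $b(J_i)\le h_j$, and each $G_i$ is porous of rank less than $j$, is not crowded, and has length at least $j$. The grains are those of the $G_i$ together with $J_1,\dots,J_k$, which receive rank $j$.
\end{defin}

For a sublayer $I$ of a porous layer, let $\sigma(I)$ be the total size of the grains which meet $I$.

\begin{lemma}\label{geom}
Let $G$ be porous.

\noindent{\rm(a)} A grain of rank $j$ is separated by at least $j$ letters from both ends of $G$ and from every other grain of rank at least $j$. Moreover $j\ge K_1^2$, and all letters outside the grains are good.

\noindent{\rm(b)} If $I$ is a prefix or a suffix of $G$, then $\sigma(I)\le2\ep|I|$.

\noindent{\rm(c)} Let $J$ have maximal rank among the grains which meet a sublayer $I$, and write $I=U(J\cap I)V$. Then $U$ is a suffix and $V$ is a prefix of a porous layer.
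\end{lemma}

\begin{proof}
Part (a) follows by induction on the rank, and from $1\le h_j$.

For (b), suppose that a prefix $I$ of \eqref{chain} meets $J_1,\dots,J_i$ but not $J_{i+1}$, and let $I'=I\cap G_i$. By induction,
\[
\sigma(I)\le(\ep+1/K_j)\big(|G_0|+\dots+|G_{i-1}|\big)+2\ep|I'|\le2\ep|I|.
\]

For (c), let \eqref{chain} be the porous sublayer of $G$ in which $J$ appears as some $J_i$. On each side it is bordered by an end of $G$ or by a grain of higher rank, so it contains $I$. Its parts before and after $J_i$ are porous.
\end{proof}

\noindent{\bf The construction.} We define sets of layers $\bC_\ell$ (\emph{clusters}) and $\bG_\ell$ (\emph{gaps}). They do not depend on the environment.

\smallskip\noindent{\bf Stage 0.} $\bC_0$ consists of the single bad letters, and $\bG_0=\{\g^n:n\ge0\}$.

\smallskip\noindent{\bf Stage $\ell\ge1$.} We obtain $\bC_\ell,\bG_\ell$ from $\bC_{\ell-1},\bG_{\ell-1}$ by two operations.

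\emph{Merging.} Let $\bS_\ell$ be the set of gaps in $\bG_{\ell-1}$ which have length $\ell-1$ or are crowded. Remove these from the set of gaps. Add to the set of clusters all \emph{runs}
\[
J_0G_1J_1\cdots G_kJ_k,\qquad k\ge1,\quad J_i\in\bC_{\ell-1},\quad G_i\in\bS_\ell.
\]

\emph{Dissolving.} Remove the clusters $J$ with $b(J)\le h_\ell$. Add to the set of gaps all layers \eqref{chain} in which the $J_i$ are clusters just removed and $G_i\in\bG_{\ell-1}\setminus\bS_\ell$. These layers are porous of rank $\ell$.

\smallskip
By induction, the gaps in $\bG_\ell$ are porous and have length at least $\ell$, and the clusters in $\bC_\ell$ have $b>h_\ell$. A run of stage $\ell$ is longer than $\ell$, so it is not dissolved at that stage. Hence a grain of rank $j$ in a gap belongs to $\bC_{j-1}$ and has $h_{j-1}<b\le h_j$.

A \emph{factorization} of a layer is a representation $G_0J_1G_1\cdots J_kG_k$, $k\ge0$, in terms of the current gaps and clusters.

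\begin{lemma}\label{unique}
After each operation, every layer has at most one factorization. A layer which has a factorization keeps one under dissolving. It keeps one under the merging of stage $\ell$ unless its first or last gap is in $\bS_\ell$.
\end{lemma}

\begin{proof}
At stage $0$ every layer has exactly one factorization. Given a factorization after an operation, expand the new runs, or the new gaps, into their constituents. This gives the unique factorization before the operation. The later one is recovered from it by grouping together the terms which are linked by removed gaps, or by removed clusters. The same grouping proves the other assertions.
\end{proof}

In particular, the grains of a gap are well defined.

\section{Passable gaps}\label{sec:pass}

We show that a porous layer behaves almost like a good one. Put $\beta=(1-s)/2+\ep$.

\begin{lemma}\label{hom}
There is $\la_0=\la_0(p_G,\ep)>0$ such that $Ee^{\la Y(\g^n)}\le e^{\la\beta n}$ for all $n\ge0$ and $0\le\la\le\la_0$.
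\end{lemma}

\begin{proof}
By (H2), $a_*=\sup_na(\g^n)$ is finite. Fix an integer $n_0>4a_*/\ep$. By Lemma \ref{edge}, $Y(\g^n)$ has an exponential moment. So by (H1), for $n\le n_0$ and small $\la$, the bound holds with $\beta-\ep/2$ in place of $\beta$. Cut a longer layer into pieces of length at most $n_0$, with at most $n/n_0$ cuts. By Lemma \ref{edge} each cut costs a factor at most $(1-\la a_*)^{-1}\le e^{2\la a_*}$.
\end{proof}

Define
\[
\psi(n)=e^{-\ep\la_0n}+e^{-\ep K_n/2},\qquad\zeta(h)=2\sum_{i\ge0}\psi\big(h(1+s/2)^i\big).
\]
Both functions are as small as we wish once their argument and $T$ are large.

\begin{prop}\label{pass}
{\rm(a)} If $I$ is a sublayer of a porous layer and the largest rank of a grain which meets $I$ is $j$, then $a(I)\le d_j$.

\noindent{\rm(b)} If $I$ is a prefix or suffix of a porous layer and $|I|=n\ge1$, then
\[
P\big(r(I)<(s/2-8\ep)n\big)\le\psi(n).
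\]
{\rm(c)} If $I$ is a prefix of a porous layer, a given bottom site starts a crossing of $I$ with probability at least $\theta/2$. For $1\le h\le|I|$, the probability that it starts a crossing of the first $h$ letters but none of $I$ is at most $\zeta(h)$. The same holds for suffixes and crossings which end at a given top site.
\end{prop}

\begin{proof}
{\bf Step 1.} We show that (a) for all ranks less than $n$ implies (b) and (c) for all lengths up to $n$.

Let $0\le\la\le\min\{\la_0,1/(2d_n)\}$. If $I$ meets only grains of rank less than $n$, then
\[
Ee^{\la Y(I)}\le e^{\la(\beta|I|+3\sigma(I))}.
\]
This follows from Lemma \ref{hom} by induction on the number of grains which meet $I$. Indeed, apply Lemma \ref{edge} at a grain of maximal rank, of size $d$ say. Its length and $a(I)$ are at most $d$, and $e^{\la d}/(1-\la d)\le e^{3\la d}$. By Lemma \ref{geom}, every prefix or suffix $I$ of length at most $n$ therefore satisfies
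\begin{equation}\label{mgf}
Ee^{\la Y(I)}\le e^{\la(\beta+6\ep)|I|}.
\end{equation}
Markov's inequality gives (b).

For (c), let $|I|=n$ and let the site be $0$. Suppose it starts a crossing of the first $k-1$ letters but not of the first $k$, where $h<k\le n$. By Lemma \ref{planar}(b), up to a reflection, the prefix of length $k$ has $r<0$. Let $n'$ be the smallest number of the form $\lfloor n(1+s/2)^{-i}\rfloor$ which is at least $k$. Then $n'<(1+s/2)k$. Since the edge advances by at most $1/2$ per letter, the prefix of length $n'$ has $r<sn'/4\le(s/2-8\ep)n'$. Summing (b) over the possible $n'>h$ gives the bound $\zeta(h)$. The first $\lfloor K_1^2\rfloor$ letters are good, so the probability of starting a crossing is at least $\theta-\zeta(\lfloor K_1^2\rfloor)\ge\theta/2$. For suffixes use the backward edge.

\smallskip
It remains to prove (a) for rank $j$, assuming it for smaller ranks. Let $I$ be as in (a) and put $L=\lceil jK_j^{-3/2}\rceil$. Then $\sqrt{K_1}\le L\le j/4$, so Step 1 applies to lengths up to $4L$. Every grain which meets $I$ has $b\le L/\sqrt{K_1}$.

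\smallskip\noindent{\bf Step 2.} Fix $\eta>0$. We claim that for large $T$, every sublayer $I_0$ of $I$ with $|I_0|\le4L$ satisfies
\begin{equation}\label{local}
a(I_0)\le\eta L,\qquad\text{and}\qquad P\big(r(I_0)<sL/8\big)\le2e^{-s/(16\eta)}\ \text{ if }|I_0|\ge L.
\end{equation}
Write $I_0=UJ_0V$ as in Lemma \ref{geom}(c), with $U$ and $J_0$ empty if $I_0$ meets no grain. Let $q$ be a large integer and $h=\lfloor L/q\rfloor$. For large $T$, both $|J_0|$ and $a(J_0)$ are at most $\min\{h,\ep L\}$.

On the bottom of $J_0$ take $q$ windows of $h$ sites whose left ends are $4h$ apart. With probability at least $1/2$ a crossing of $J_0$ starts in a given window; select the leftmost one. By (c), with conditional probability at least $\theta^2/4$ it extends through $\min\{h,|U|\}$ letters downwards and $\min\{h,|V|\}$ letters upwards. These $q$ trials use disjoint sets of sites. Using (c) again, and \eqref{f} for a window of $4L$ sites,
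\[
e^{-8L/a(I_0)}\le(1-\theta^2/8)^q+2q\zeta(h).
\]
Taking $q$ and then $T$ large gives the first claim. For the second, apply Lemma \ref{edge} and \eqref{mgf} with $\la=1/(2\eta L)$. This gives $Ee^{\la Y(I_0)}\le2e^{\la(\beta+7\ep)|I_0|}$, and Markov's inequality finishes the proof of \eqref{local}.

\smallskip\noindent{\bf Step 3.} If $|I|\le4L$ we are done. Otherwise write $I=I_1\cdots I_k$ with $L\le|I_i|\le2L$, and put $w=\lfloor sL/20\rfloor$. For $x\in\mathbb Z$ and $1\le i<k$, let $Q_{x,i}$ be the window $[xw,(x+1)w)$ on the top of $I_i$. Call $(x,i)$ \emph{passable} if a crossing of $I_iI_{i+1}$ visits $Q_{x,i}$ and if, in $I_{i+1}$,
\[
(-\infty,xw]\to[(x+2)w,\infty)\quad\text{and}\quad[(x+2)w,\infty)\to(-\infty,xw].
\]
Suppose that $(x_i,i)$ is passable for $1\le i<k$, with $x_{i+1}-x_i\in\{0,1\}$. Lemma \ref{planar}(a), applied in $I_2,\dots,I_{k-1}$, joins the visited sites of successive windows. So a crossing of $I$ visits $Q_{x_1,1}$.

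Passability has a range of dependence bounded in terms of $s$. By \eqref{f} and \eqref{local}, its probability tends to one as $\eta\to0$. By \cite{LSS}, a field with bounded range of dependence and marginals close enough to one dominates a product measure of any prescribed density less than one. Fix $\eta$ so that this applies with density $(1+p_c)/2$. By (H2), the probability that no crossing of $I$ visits $Q_{1,1}\cup\dots\cup Q_{z,1}$ is at most $Ce^{-cz}$. Hence $a(I)\le w/c\le d_j$.
\end{proof}

\section{Drilling through clusters}\label{sec:drill}

\begin{prop}\label{merge}
Let $G$ be porous and $\ell=|G|+1$. Let $J,J'$ be nonempty layers, and put $b=b(J)$, $b'=b(J')$.

\noindent{\rm(a)} We have $b(JGJ')\le C\max\{b,\ell\}\max\{b',\ell\}/\ell$.

\noindent{\rm(b)} There is $\ga=1+O(\ep)$ with the following property, for all large $m$. If $\ell\ge K_1$, $|J|,|J'|\le\ell$ and $b,b'\ge K_1\ell$, then
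\[
b(JGJ')\le\ga\,\frac{bb'}{s\ell}.
\]
\end{prop}

\begin{proof}
In both cases $|JGJ'|$ obeys the stated bound, so it suffices to estimate $a(W)$ for $W=(JGJ')^+$. Throughout, $x$ is a bottom site and $y$ a top site of $G$.

(a) If $|G|$ exceeds a suitable constant and $|x-y|\le s|G|/4$, then Lemma \ref{planar}(a), Proposition \ref{pass} and Harris' inequality give
\[
P(x\to y)\ge\theta^2/4-2\psi(|G|)\ge\theta^2/8.
\]
A shorter $G$ has only good letters, and then $P(x\to y)\ge c$ for $|x-y|\le1/2$. So in every case each $y$ has a window of at least $c\ell$ sites $x$ with $P(x\to y)\ge c$, and vice versa.

Let $B=\max\{b,\ell\}$ and $B'=\max\{b',\ell\}$. We assume $B\le B'$; otherwise exchange the roles of $x$ and $y$. Fix a window of $\lceil B'\rceil$ sites on the top of $G$. By \eqref{f}, with probability at least $1/2$ one of them starts a crossing of $J'\g^m$. Let $y$ be the leftmost such site. With conditional probability at least $1-e^{-c\ell/B}$, a crossing of $\g^mJ$ ends in the window attached to $y$. Hence a crossing of $W$ visits the fixed window with probability at least $c\ell/B$. Since $|W|\le CB'$, \eqref{f2} gives $a(W)\le CBB'/\ell$.

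(b) Now $b=a(J^+)$ and $b'=a(J'^+)$. Also $|G|\ge2m$, and the first and last $m$ letters of $G$ are good. Call $x$ \emph{alive} if it starts a crossing of the first $m$ letters of $G$, and call $y$ alive if it ends a crossing of the last $m$ letters. By (H2) there is $q=q(p_G,\ep)$ such that any $q$ sites on the bottom, or on the top, include an alive one with probability at least $1-\ep$.

Fix a window of $z=\lceil\ep b'\rceil$ sites on the top of $G$. Let $A'$ be the set of its sites which start a crossing of $J'\g^m$. Let $A_y$ be the set of sites $x$ with $|x-y|\le(s/2-8\ep)|G|$ which end a crossing of $\g^mJ$. If one of these sets has more than $q$ elements, keep only the $q$ leftmost.

Let $\rho'$ and $\rho$ be the probabilities that $A'$, respectively $A_y$, contains an alive site. Before truncation, these events say that a crossing of $J'^+$, respectively $J^+$, visits a given window. Truncation loses a factor of at most $1-\ep$. So by \eqref{f},
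\[
\rho'\ge(1-O(\ep))\,z/b',\qquad\rho\ge(1-O(\ep))\,s\ell/b.
\]
By independence, with probability at least $\rho\rho'$ there are alive sites $y\in A'$ and $x\in A_y$.

Each site is alive with probability at least $\theta$, so $P(A'\ne\emptyset)\le\rho'/\theta$ and $P(A_y\ne\emptyset)\le\rho/\theta$. The expected number of pairs $y\in A'$, $x\in A_y$ is thus at most $q^2\theta^{-2}\rho\rho'$, and these pairs are independent of the configuration in $G$. By Lemma \ref{planar}(a) and Proposition \ref{pass}, a given pair is alive but not connected in $G$ with probability at most $2\zeta(m)+2\psi(|G|)$. For large $m$ and $T$ this is at most $\ep\theta^2/q^2$.

Hence a crossing of $W$ visits the fixed window with probability at least $(1-\ep)\rho\rho'$. Since $|W|\le4\ell\le\ep z$, the result follows from \eqref{f2}.
\end{proof}

We fix such a $\ga$ with $\ga\ge1+2\ep$. Let $\theta_m$ be the probability that a given bottom site starts a crossing of $\g^m$. Then $\theta_m\downarrow\theta/p_G$ as $m\to\infty$.

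\begin{lemma}\label{single}
A single bad letter $p$ satisfies $b(p)\le C/p$, and $p\,b(p)\to\theta_m^{-2}$ as $p\to0$.
\end{lemma}

\begin{proof}
Let $a=a(\g^mp\,\g^m)$. A given site of the bad line lies on a crossing with probability $p\theta_m^2$, and two given sites do so with probability at most $p^2$. By \eqref{f} and \eqref{f2}, for every $z\ge1$,
\[
\frac{zp\theta_m^2-z(z-1)p^2}{z+2m+1}\le\frac1a\le-\log(1-p\theta_m^2).
\]
Take $z=1$ and $z=\lceil p^{-1/2}\rceil$.
\end{proof}

\section{The flow of mass}\label{sec:flow}

Let $\pi$ be the measure on layers whose restriction to layers of length $n$ is the law of $W_n$. By independence, the $\pi$-integral of a nonnegative function over a set of concatenations is at most the multiple integral over the factors. There is equality if the concatenation determines its factors. Define
\[
\mu(dJ)=\frac2s\,b(J)\,\pi(dJ),\qquad \om(J)=T+\log b(J),\qquad x_\ell(J)=\log\frac{b(J)}{h_\ell}.
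\]
The \emph{mass} of a set of layers is its $\mu$-measure, and its \emph{$\om$-mass} is the integral of $\om$ over it with respect to $\mu$. Let $\nu_\ell$ be the image under $x_\ell$ of the restriction of $\mu$ to $\bC_\ell$. It is a measure on $(0,\infty)$. Write $\nu(\phi)=\int\phi\,d\nu$ and
\[
u_\ell=\nu_\ell(1),\qquad v_\ell=\int x\,\nu_\ell(dx).
\]
If $b(J)>h_{\ell-1}$, then
\begin{equation}\label{omega}
t_\ell/2+x_{\ell-1}(J)\le\om(J)\le t_\ell+x_{\ell-1}(J).
\end{equation}

Put $H=1000$ and $H'=2He^{213}$. Throughout this section we assume that $u_0\le1/T$ and that, for some $N\ge0$,
\begin{equation}\label{IN}
u_\ell\le H'/t_\ell\quad\text{and}\quad v_\ell\le\ga\qquad\text{for }0\le\ell<N.
\end{equation}
All estimates are uniform in $N$. By \eqref{omega}, the $\om$-mass of $\bC_{\ell-1}$ is at most $C$ for $1\le\ell\le N$.

Put $\al_\ell=t_\ell^{-3/5}/\ell$. For $\tau\in\{T,2T,4T,\dots\}$ let
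\[
D_\tau=\{1\le\ell\le N:\tau\le t_\ell<2\tau\},\qquad\bC(\tau)=\bigcup_{\ell\in D_\tau}\bC_{\ell-1}.
\]
Note that $\sum_{\ell\in D_\tau}1/\ell\le\tau+1$, and that
\begin{equation}\label{life}
\ell\le C\tau^{1/5}b(J)\quad\text{if }\ell\in D_\tau\text{ and }J\in\bC_{\ell-1}.
\end{equation}

\begin{lemma}\label{crude}
For $1\le\ell\le N$ and all $\tau$ the following hold.

\noindent{\rm(a)} The crowded gaps of length $n$ in $\bG_0\cup\dots\cup\bG_{\ell-1}$ have $\pi$-measure at most $n^{-5}$. There are none if $n<K_1^2$.

\noindent{\rm(b)} The runs of stage $\ell$ with $k$ gaps have mass at most $(C\al_\ell)^ku_{\ell-1}$ and $\om$-mass at most $(C\al_\ell)^k$.

\noindent{\rm(c)} The set $\bC(\tau)$ has $\om$-mass at most $C\tau^{2/5}$ and mass at most $C\tau^{-3/5}$.

\noindent{\rm(d)} $V_\ell:=\int_{\bC_\ell}|J|\,\om(J)\,\mu(dJ)\le C(\sqrt\ell+\ell\,t_\ell^{-3/5})$.
\end{lemma}

\begin{proof}
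We prove (a)--(c) together by induction on the stage.

\emph{Part {\rm(a)} at stage $\ell$ implies {\rm(b)} at stage $\ell$.} For $G\in\bS_\ell$ put $n_G=(|G|+1)/\ell\ge1$. By (a),
\begin{equation}\label{S}
\int_{\bS_\ell}n_G^3\,d\pi\le C,\qquad\int_{\{G\in\bS_\ell\text{ crowded}\}}n_G^3\,d\pi\le C/\ell^3.
\end{equation}
Let $J,J'$ be layers with $b,b'>h_{\ell-1}$, and write $\om=\om(J)$, $\om'=\om(J')$. Since $|G|+1\le en_GK_\ell^2\min\{b,b'\}$, Proposition \ref{merge}(a) gives $b(JGJ')\le CK_\ell^4n_Gbb'/\ell$. As $\om,\om'\ge t_\ell/2$, taking logarithms gives $\om(JGJ')\le Cn_G\om\om'/t_\ell$. Therefore
\begin{equation}\label{mult}
\begin{aligned}
b(JGJ')&\le C\al_\ell n_G^2\,bb'\min\{\om,\om'\},\\
b(JGJ')\,\om(JGJ')&\le C\al_\ell n_G^2\,bb'\om\om'.
\end{aligned}
\end{equation}
Every run has $b>\ell>h_{\ell-1}$, so \eqref{mult} can be iterated along a run. Integration gives (b).

\emph{Part {\rm(b)} at the stages before $\ell$ implies {\rm(c)} for the clusters formed before stage $\ell$.} A cluster of $\bC(\tau)$ is present at the start of the first stage of $D_\tau$, or is a run of a stage in $D_\tau$. So the $\om$-mass is at most $C+C\sum_{j\in D_\tau}\al_j\le C\tau^{2/5}$. For the mass, use $\om\ge\tau/2$.

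\emph{This part of {\rm(c)} implies {\rm(a)} at stage $\ell$.} A cluster dissolved at a stage $j<\ell$ lies in $\bC_{j-1}$ and has size $d_j\le eK_jb$. So the $\pi$-integral of the size over all these clusters is at most $\sum_\tau C\tau^{1/10-3/5}\le\ep/8$.

A crowded gap of length $n$ has a grain, so $n\ge K_1^2$. Put $j_0=n/(\log n)^2$. By Lemma \ref{geom}(a), the $i$-th largest rank of its grains is at most $n/i$. The grains of rank above $j_0$ therefore have total size at most
\[
n(1+2\log\log n)/K_{j_0}\le\ep n/2.
\]
So the remaining grains have total size at least $\ep n/2$.

For an interval $I\subset\{1,\dots,n\}$, let $X_I=e^{d_j/j_0}-1$ if $(p_i)_{i\in I}$ is a cluster dissolved at a stage $j\le\min\{j_0,\ell-1\}$, and let $X_I=0$ otherwise. Since $d_j\le j_0$, we have $\sum_IEX_I\le\ep n/(4j_0)$. Let $Z$ be the sum of $\prod_{I\in\mathcal F}X_I$ over all families $\mathcal F$ of disjoint intervals. By independence, $EZ\le e^{\ep n/(4j_0)}$. If $W_n$ is one of the crowded gaps in (a), then $Z\ge e^{\ep n/(2j_0)}$. This has probability at most $e^{-\ep(\log n)^2/4}\le n^{-5}$. As (a) contains no constant, the constants do not grow in the induction.

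For (d), write the length of a run as the sum of the lengths of its constituents. Then \eqref{S} and \eqref{mult} give
\[
V_\ell\le V_{\ell-1}+C\al_\ell(V_{\ell-1}+\ell)\le\Big(1+\frac1{2\ell}\Big)V_{\ell-1}+Ct_\ell^{-3/5}.
\]
Since $V_0\le C$, we get $V_\ell\le C\sqrt\ell\,(1+\sum_{j\le\ell}j^{-1/2}t_j^{-3/5})$. This implies (d), because $j^{1/4}t_j^{-3/5}$ increases with $j$.
\end{proof}

By (b), the bound $u_\ell\le C/t_\ell$ holds also for $\ell=N$.

\begin{lemma}\label{typical}
If $N\le n\le2K_1(N+1)$, then $P(W_n\in\bG_N)=1-o(1)$.
\end{lemma}

\begin{proof}
Suppose $W_n\notin\bG_N$. By Lemma \ref{unique}, either $W_n$ contains a layer of $\bC_N$, or it loses its factorization at some stage $\ell\le N$. The first event has probability at most $n\pi(\bC_N)\le Cnu_N/h_N=o(1)$.

In the second case, either $W_n\in\bS_\ell$, or $W_n$ begins with a layer in $\bS_\ell\bC_{\ell-1}$, or it ends with one in $\bC_{\ell-1}\bS_\ell$. If $W_n\in\bS_\ell$ it is crowded, since $n>\ell-1$. By Lemma \ref{crude}(a), this happens for some $\ell$ with probability $o(1)$. By \eqref{S}, \eqref{life} and Lemma \ref{crude}(c), the other possibilities have total probability at most
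\[
C\sum_{\ell\le N}\pi(\bC_{\ell-1})\le C\sum_\tau\tau^{1/5}\mu(\bC(\tau))\le C\sum_\tau\tau^{-2/5}=o(1).\qedhere
\]
\end{proof}

\begin{lemma}\label{flow}
There are numbers $e_\ell\ge0$ with $\sum_{\ell=1}^Ne_\ell=o(1)$ and the following property. Let $\phi$ be a concave nondecreasing $C^1$ function on $[0,\infty)$ with $\phi(0)=0$ and $\phi'(0)=1$. Then, for $1\le\ell\le N$,
\begin{align}
\nu_\ell(\phi)&\le\nu_{\ell-1}(\phi)-\frac1\ell\,\nu_{\ell-1}(\phi')+\frac\ga{2\ell}\,(\nu_{\ell-1}*\nu_{\ell-1})(\phi)+e_\ell,\label{flow1}\\
u_\ell&\le u_{\ell-1}\Big(1+\frac{u_{\ell-1}}\ell+e_\ell\Big).\label{flow2}
\end{align}
\end{lemma}

\begin{proof}
Call $J\in\bC_{\ell-1}$ \emph{irregular} at stage $\ell$ if $|J|>\ell$ or $b(J)<K_1\ell$. Let $w_\ell$ be the $\om$-mass of the irregular clusters, and put
\[
e_\ell=C\al_\ell\big(w_\ell+1/\ell+1/t_\ell+\mathbf 1_{\{\ell<K_1\}}\big).
\]
The last three terms contribute $o(1)$ to $\sum e_\ell$. The clusters with $|J|>\ell$ contribute at most $V_{\ell-1}/\ell\le C(\ell^{-1/2}+t_\ell^{-3/5})$ to $w_\ell$, and hence $o(1)$ to $\sum e_\ell$. For a given $J$, consider the stages $\ell\in D_\tau$ with $J\in\bC_{\ell-1}$ and $b(J)<K_1\ell$. By \eqref{life}, the sum of $1/\ell$ over them is at most $C\log\tau$. By Lemma \ref{crude}(c), the clusters with $b<K_1\ell$ therefore contribute at most $\sum_\tau C\tau^{-3/5}\tau^{2/5}\log\tau=o(1)$ to $\sum e_\ell$.

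The set $\bC_\ell$ consists of the runs of stage $\ell$ and of those clusters of $\bC_{\ell-1}$ which are not dissolved. Call a run \emph{principal} if $\ell\ge K_1$ and it has the form $JGJ'$, with $|G|=\ell-1$ and neither $J$ nor $J'$ irregular. For such a run, Proposition \ref{merge}(b) gives
\[
\frac2s\,b(JGJ')\le\frac\ga{2\ell}\cdot\frac2s\,b(J)\cdot\frac2s\,b(J'),\qquad x_\ell(JGJ')\le x_{\ell-1}(J)+x_{\ell-1}(J').
\]
The layers of length $\ell-1$ have total $\pi$-measure one. So the principal runs contribute at most the convolution term to \eqref{flow1}, and at most $u_{\ell-1}^2/\ell$ to $u_\ell$.

Any other run has $\ell<K_1$, an irregular constituent, a crowded gap, or at least two gaps. By \eqref{S}, \eqref{mult} and Lemma \ref{crude}(b), these runs have mass at most $e_\ell u_{\ell-1}$ and $\om$-mass at most $e_\ell/2$. This proves \eqref{flow2}. Since $\phi(x_\ell)\le\om$, they contribute at most $e_\ell/2$ to $\nu_\ell(\phi)$.

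Finally let $J\in\bC_{\ell-1}$ and $x=x_{\ell-1}(J)$. We have $\log(h_\ell/h_{\ell-1})\ge y:=(1-1/t_\ell)/\ell$. So the contribution of $J$ to $\nu_\ell(\phi)$ is at most
\[
\phi((x-y)^+)\le\phi(x)-y\phi'(x)+y\mathbf 1_{\{x<1\}}.
\]
Clusters with $x<1$ are irregular, so their mass is at most $2w_\ell/t_\ell$. Integration gives the first two terms of \eqref{flow1}, with an error at most $(u_{\ell-1}+2w_\ell)/(\ell t_\ell)\le e_\ell/2$.
\end{proof}

Since $\ga>1$, inequality \eqref{flow1} alone cannot control $v_\ell$ near the threshold. However, $\nu_N$ is defined by true resistances, and so Proposition \ref{ext} can be applied afresh at every stage.

\begin{lemma}\label{link}
If \eqref{R} holds, then $v_N\le\ga$.
\end{lemma}

\begin{proof}
Let $n=\lceil K_1(N+1)\rceil$ and $F(a)=a\log^+(a/(C_*n))$. Let $\bC'$ be the set of $J\in\bC_N$ with $|J|\le\sqrt{K_1}(N+1)$. By Lemma \ref{crude}(d), the rest of $\bC_N$ contributes $o(1)$ to $v_N$; it is empty if $N=0$.

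Consider the layers $GJG'$ of length $n$, where $J\in\bC'$ and $G,G'\in\bG_N$ have length at least $N+m$. By Lemma \ref{unique}, such a layer determines its three factors. For each $J$ there are $(1-o(1))n$ choices of the lengths of $G$ and $G'$. By Lemma \ref{typical}, for each choice the pairs $(G,G')$ have measure $1-o(1)$. Each of these layers contains $J^+$. Since $|J|\le n$,
\[
F(a(GJG'))\ge F(b(J))\ge b(J)\,\big(x_N(J)-C\log t_N\big)^+.
\]
Proposition \ref{ext}(b) now gives
\[
1+\ep\ge\frac2{sn}\,EF(a(W_n))\ge(1-o(1))\big(v_N-Cu_N\log t_N-o(1)\big).
\]
As $u_N\log t_N=o(1)$, we obtain $v_N\le1+2\ep\le\ga$.
\end{proof}

\section{Conclusion of the proofs}\label{sec:concl}

It remains to propagate the bound on $u_\ell$. We take $\ep$ so small that $\ga-1$ is below a suitable absolute constant. Call a stage $j$ \emph{low} if $u_j\le H/t_j$.

\begin{lemma}\label{window}
Assume $u_0\le1/T$ and \eqref{IN}. If $j$ is low, $j<\ell\le N$ and $t_\ell\le3t_j$, then
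\[
\sum_{i=j+1}^\ell\frac{u_{i-1}}i\le212.
\]
\end{lemma}

\begin{proof}
Let $S(x)=\sin(\min\{x,\pi/2\})$. For $x,y\ge0$,
\begin{equation}\label{sine}
S(x+y)\le S(x)S'(y)+S'(x)S(y)+26\big[(x-S(x))y+(y-S(y))x\big].
\end{equation}
If $x+y\le\pi/2$, this follows from the addition formula. Otherwise we may assume $x\ge\pi/4$, so that $x-S(x)\ge1/13$. Since $1-S'(y)\le y$, we then have $S(x+y)\le S(x)+y\le S(x)S'(y)+2y$, and \eqref{sine} follows.

Put $\la=1/t_j$, $\phi(x)=S(\la x)/\la$ and $\Delta_i=1/\ga-\nu_i(\phi)$. Then $\Delta_i\le1$ and $\sum_{i=j+1}^\ell\la/i\le3$. By \eqref{sine} and \eqref{IN}, for $i<N$,
\[
\tfrac12(\nu_i*\nu_i)(\phi)\le\nu_i(\phi)\nu_i(\phi')+26\la v_i\,(\Delta_i+\ga-1/\ga).
\]
Inserting this into \eqref{flow1} gives, for $j<i\le\ell$,
\begin{equation}\label{Delta}
\Delta_i\ge\Big(1+\frac{A_i}i\Big)\Delta_{i-1}-e_i-\frac{27\la(\ga-1/\ga)}i,
\end{equation}
where
\[
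A_i=\ga\nu_{i-1}(\phi')-26\ga\la v_{i-1}\ge u_{i-1}-28\la.
\]
In the last step we used $\phi'(x)\ge1-\la x$. Let $\Pi_k=\prod_{i=j+1}^k(1+A_i/i)$. As $\la$ and the $u_{i-1}$ are small,
\begin{equation}\label{Pi}
\Pi_k\ge\exp\Big(\frac12\sum_{i=j+1}^k\frac{u_{i-1}}i-90\Big)\qquad(j<k\le\ell).
\end{equation}

By Jensen's inequality, $\nu_j(\phi)\le u_j\phi(v_j/u_j)$. The right side is nondecreasing in $u_j\le H\la$ and in $v_j\le\ga$. Hence, for $\ga$ close to one,
\[
\Delta_j\ge1/\ga-H\sin(\ga/H)\ge1/(7H^2).
\]
Divide \eqref{Delta} by $\Pi_i$ and sum over $i$. For $\ga$ close to one and $T$ large, this gives
\[
\frac1{\Pi_\ell}\ge\frac{\Delta_\ell}{\Pi_\ell}\ge\frac1{7H^2}-e^{90}\Big(\sum_{i\le N}e_i+81(\ga-1/\ga)\Big)\ge\frac1{8H^2}.
\]
The lemma follows from \eqref{Pi}, since $2(90+\log(8H^2))<212$.
\end{proof}

\begin{prop}\label{final}
Let $u_0\le1/T$, and suppose that \eqref{R} holds or that $v_0\le1/\ga-\ep$. Then \eqref{IN} holds for all $N$, and $\Theta\ge E[p_0]\,(\theta/p_G-o(1))$.
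\end{prop}

\begin{proof}
Condition \eqref{IN} is empty for $N=0$. Assume it for some $N\ge0$. We must bound $v_N$ and $u_N$.

Under \eqref{R}, Lemma \ref{link} gives $v_N\le\ga$. In the other case, \eqref{flow1} with $\phi(x)=x$ reads
\[
v_\ell\le v_{\ell-1}+\frac{u_{\ell-1}}\ell(\ga v_{\ell-1}-1)+e_\ell.
\]
By induction, $v_\ell\le v_0+e_1+\dots+e_\ell\le1/\ga$ for all $\ell\le N$.

Stage $0$ is low. Let $j$ be the last low stage in $\{0,\dots,N\}$. Suppose that $t_N>2t_j$, and let $\ell$ be the first stage with $t_\ell>2t_j$. The stages $j+1,\dots,\ell-1$ are not low, so
\[
\sum_{i=j+2}^\ell\frac{u_{i-1}}i\ge\frac H{2t_j}\,(t_j-2)>212.
\]
This contradicts Lemma \ref{window}. Hence $t_N\le2t_j$. Lemma \ref{window} and \eqref{flow2} now give $u_N\le e^{213}u_j\le H'/t_N$. This completes the induction.

By Lemma \ref{typical}, $W_N$ is porous with probability $1-o(1)$, uniformly in $N$. In that case, by Proposition \ref{pass}(c), the origin starts a crossing of $W_N$ with probability at least $\theta/p_G-\zeta(\lfloor K_1^2\rfloor)$. Independently of this, the origin is open with probability $E[p_0]$. Let $N\to\infty$.
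\end{proof}

\begin{proof}[Proof of Theorem \ref{general}]
It suffices to prove the theorem with $O(\ep)$ in place of $\ep$. Take $m$ so large that also $\theta_m^2\le(1+\ep)\theta^2/p_G^2$. Then fix $T$ so large that the $o(1)$ in Proposition \ref{final} is at most $\ep$. By Lemma \ref{single}, $u_0\le CM_0$ and
\[
b(p)\log\frac{b(p)}{h_0}\sim\frac{\log(1/p)}{\theta_m^2\,p}\qquad\text{as }p\to0.
\]
Both sides are bounded when $p$ is bounded away from $0$, and $P(p_1<p_G)\le M_0$. So if $M_0$ is small enough, then $u_0\le1/T$, $E[p_0]\ge(1-\ep)p_G$, and
\[
(1-2\ep)M_1/\kappa-\ep\le v_0\le(1+2\ep)M_1/\kappa+\ep.
\]

If \eqref{R} fails, there is exponential decay by Proposition \ref{ext}(a). If \eqref{R} holds, Proposition \ref{final} gives $\Theta\ge\theta-2\ep$ and $v_0\le\ga$, so that $M_1\le\kappa+O(\ep)$. For larger $M_1$, therefore, \eqref{R} fails. Finally, if $\kappa-M_1$ exceeds a suitable multiple of $\ep$, then $v_0\le1/\ga-\ep$, and Proposition \ref{final} again gives $\Theta\ge\theta-2\ep$.
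\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Here $M_0=\de/p_B$ and $M_1=M_0\log(1/p_B)$. Let $\ep<\min\{\kappa,\theta\}$. For small $p_B$, Theorem \ref{general} applies to all $\de$ with $M_1\le2\kappa$. Connection probabilities are nonincreasing in $\de$, so we obtain (a) and the exponential decay for $\de>\de_c$. We also obtain $\Theta\ge\theta-\ep$ for all $\de<\de_c$.

The probability that the origin is joined to $H_n$ is a polynomial in $\de$. It is therefore at least $\theta-\ep$ at $\de=\de_c$ as well. Let $n\to\infty$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{llogl}]
If the integral is finite, then $M_0$ and $M_1$ tend to $0$ with $\de$, and Theorem \ref{general} applies. Suppose it is infinite and $\de>0$. We have $a(W_1)=-1/\log(1-p_1)\ge1/p_1-1$, so the expectation in Proposition \ref{ext}(b) is infinite for $n=1$. Hence \eqref{R} fails and $\Theta=0$.
\end{proof}

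\end{document}
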